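\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[english]{babel}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}

\title{A superrigidity theorem for higher rank algebraic groups over non-archimedean local fields, and their lattices, acting on CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}

\textit{Let $G$ be an almost simple algebraic group of rank at least two over a non-archimedean local field, and let $\Gamma$ be $G$ or any lattice in $G$. We show that every continuous non-evanescent isometric action of $\Gamma$ on a complete CAT(0) space fixes a point or preserves a convex copy of the Bruhat-Tits building of $G$, up to scaling. Nothing is assumed on the field, nor on the dimension, local compactness or singularities of the space. If the space is proper or has finite telescopic dimension, it is enough that $\Gamma$ fixes no point at infinity. In particular, the building is the only minimal CAT(0) space on which $G$, or a cocompact lattice in $G$, acts properly and cocompactly.}

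\section{Introduction}

The superrigidity theorem of Margulis \cite{margulis} describes how a lattice of higher rank can act on a symmetric space or on a Bruhat-Tits building. Geometric superrigidity asks whether this description survives when the target is only assumed to have non-positive curvature; see \cite{pansu} for a survey. For lattices in Lie groups, harmonic maps give a positive answer for many targets \cite{gs,msy,duchesne,bdm}. For irreducible lattices in products, Monod \cite{monod} has treated arbitrary complete CAT(0) spaces; see also \cite{gkm}.

Much less is known for simple groups over non-archimedean fields. Viola \cite{viola} recently proved that in higher rank such a group fixes a point whenever it acts continuously on a non-positively curved symmetric space of infinite dimension and finite rank, under some conditions on the field. He obtained the same for cocompact lattices when the residue field is large. Here we deal with all CAT(0) spaces, all non-archimedean local fields and all lattices.

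Throughout, $\mathbb{F}$ is a non-archimedean local field, $G$ is the group of $\mathbb F$-points of a connected almost simple algebraic $\mathbb F$-group with $\mathrm{rank}_\mathbb{F}(G)\geq2$, and $\Sigma$ is its Bruhat-Tits building.

\begin{dfn}
A map $f:\Sigma\to X$ is a \textit{homothety} of ratio $c\geq0$ if $d(f(x),f(x'))=c\,d(x,x')$ for all $x,x'$. Following \cite{monod}, an isometric action on $X$ of a group with compact generating set $Q$ is \textit{non-evanescent} if the set $\{y\in X:\sup_{g\in Q}d(y,gy)\leq R\}$ is bounded for every $R$.
\end{dfn}

Our main result is:

\begin{thm}\label{Main}
Let $\Gamma$ be $G$ or a lattice in $G$, acting continuously by isometries on a complete CAT(0) space $X$. Assume one of the following:
\begin{enumerate}[label=(\alph*)]
\item the action is non-evanescent;
\item $X$ has finite telescopic dimension and $\Gamma$ fixes no point in $\partial X$.
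\end{enumerate}
Then there is a $\Gamma$-equivariant homothety $\Sigma\to X$. Thus $\Gamma$ fixes a point of $X$, or preserves a closed convex subset that is equivariantly isometric to a rescaling of $\Sigma$.
\end{thm}

For proper $X$, condition (a) just says that $\Gamma$ fixes no point in $\partial X$. The telescopic dimension is the supremum of the geometric dimensions of the asymptotic cones \cite{caply}. It is finite for all finite-dimensional spaces, for instance for complete Euclidean buildings, discrete or not.

For spaces with extensible geodesics, Caprace and Monod proved that the building is the only cocompact model of $G$ (\cite{capmon}, Theorem 1.4), and Leeb \cite{leeb} proved the corresponding statement for cocompact lattices. We can remove this hypothesis:

\begin{thm}\label{Main2}
Let $\Gamma$ be $G$ or a cocompact lattice in $G$, acting continuously, properly and cocompactly by isometries on a proper CAT(0) space $X$. Then $X$ contains a $\Gamma$-invariant convex copy of a rescaling of $\Sigma$. If $X$ has no smaller non-empty invariant closed convex subset, it is a rescaling of $\Sigma$.
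\end{thm}

\begin{proof}[Proof, given Theorem \ref{Main}]
The group $\Gamma$ lies in no proper parabolic subgroup, so its action on $\Sigma$ is non-evanescent. Since $X$ is equivariantly quasi-isometric to $\Sigma$, the same holds for $X$. The homothety has positive ratio because the orbits are unbounded.
\end{proof}

Earlier geometric work on these groups rests on the method of Garland \cite{garland}, adapted to non-linear targets by Wang \cite{wang}, Gromov \cite{gromov} and Izeki-Nayatani \cite{izna}. It requires a lower bound for the spectral gap of the links of $\Sigma$ with values in the tangent cones of $X$. Such bounds are available when these cones are close to Hilbert spaces, and they lead to fixed points. We make no use of the links of $\Sigma$.

\begin{rmk}
Some assumption on the action is needed. On the warped product $\mathbb R\times_{e^t}\Sigma$, which is CAT(0) \cite{albi}, the group $\Gamma$ has no fixed point although all translation lengths vanish. In rank one both theorems fail \cite{bim,monodpy}.
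\end{rmk}

\begin{rmk}
The spaces studied in \cite{viola} have finite telescopic dimension and their geodesics do not branch. So Theorem \ref{Main} gives a fixed point in $X\cup\partial X$, and Section 3 of \cite{viola} turns it into a fixed point in $X$. The results of \cite{viola} therefore hold for every $\mathbb F$ and every lattice.
\end{rmk}

We will deduce Theorem \ref{Main} from a statement with no assumption on the action:

\begin{thm}\label{main}
Let $G$ act continuously by isometries on a complete CAT(0) space $X$. There is $c\geq0$ such that, for every finite $B\subset\Sigma$ and $\varepsilon>0$, some $G$-equivariant map $f:\Sigma\to X$ satisfies $|d(f(x),f(x'))-c\,d(x,x')|\leq\varepsilon$ for all $x,x'\in B$.
\end{thm}

The proof goes as follows. An equivariant map sends each point $x$ to a point fixed by its stabilizer. We relax this condition, and only ask for a point fixed by the congruence subgroup of depth $r>0$ at $x$. Root groups of depth close to $r$ commute on such points. This yields a Bochner inequality in any CAT(0) space, which shows that a single map from a plane in $\Sigma$ can minimize the energy of all periodic lines (Section 2). We use this to build convex products in limits of $X$ (Section 3). Higher rank provides a symmetry that is incompatible with these products unless they are degenerate, and it follows that the minimal energy does not depend on $r$ (Section 4). Comparing $r\to\infty$ with $r\to0$ produces the building (Section 5). General facts on CAT(0) spaces are collected in the Appendix.

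\begin{rmk}
Adding up local inequalities over a complex is the idea of Garland and Wang. Lemma \ref{polygon} is a relative of the Wirtinger inequalities of \cite{gromov,pansu}, and Section 3 is a local analogue of the splitting theorem of \cite{monod}. Root groups of varying depth also drive the fixed point theorems for Banach spaces in \cite{oppenheim,laatsalle}.
\end{rmk}

\section{Minimizing the energy of all lines at once}

From here until Section \ref{conclusion}, $G$ acts continuously by isometries on a complete CAT(0) space $X$. We write $X^H$ for the fixed set of a subgroup $H$. The goal of this section is Theorem \ref{minimal}.

\subsection{The building of $G$ and its congruence subgroups}

Let $S$ be a maximal split torus, with apartment $\mathcal A$, Weyl group $W$ and root system $\Phi$. The latter is irreducible but possibly non-reduced. Let $Z_0$ be the maximal compact subgroup of the centralizer of $S$. The fixed set in $\mathcal A$ of a non-trivial element of a root group is a half-apartment. We take as origin a point $o$ that lies on the boundary of such a half-apartment for every root $\alpha$ with $2\alpha\notin\Phi$. (Arrange this for a basis of these roots, and apply the resulting reflections.)

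Roots are now linear forms on $\mathcal A$. For some integer $n_0$, all these half-apartments have the form $\{\beta+k\geq0\}$ with $k\in\frac1{n_0}\mathbb Z$. Put $\Psi=\Phi+\frac1{n_0}\mathbb Z$. For $\psi=\beta+k\in\Psi$, let $U_\psi$ be the compact group of elements of the root group of $\beta$ that fix $\{\psi\geq0\}$. We use the following standard facts (\cite{bruhattits}, Sections 6 and 7; for the last one see also \cite{moyprasad} and \cite{kapr}, Section 13.2).

\begin{enumerate}[label=(B\arabic*)]
\item If the linear parts of $\psi,\psi'$ are not proportional, then $[U_\psi,U_{\psi'}]$ lies in the group generated by the $U_{i\psi+j\psi'}$ with $i,j\geq1$ and $i\psi+j\psi'\in\Psi$. The normalizer of $S$ permutes the $U_\psi$ according to its action on $\mathcal A$.
\item If $\alpha\in\Phi$ and $2\alpha\notin\Phi$, then $L_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$ contains an element that normalizes $S$ and acts on $\mathcal A$ as the reflection $\rho_\alpha$ in $\ker\alpha$.
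\item The group $G'$ generated by $Z_0$ and the root groups is open, normal and of finite index in $G$. Its action on $\Sigma$ is type-preserving and strongly transitive. The stabilizer in $G'$ of $x\in\mathcal A$ is the compact open group $P_x$ generated by $Z_0$ and the $U_\psi$ with $\psi(x)\geq0$.
\item There are subgroups $Z_r\subset Z_0$, $r>0$, decreasing to the identity, such that for $x\in\mathcal A$ the groups $G_{x,r}=\langle Z_r,\ U_\psi:\psi(x)\geq r\rangle$ are compact and open. They satisfy $[G_{x,r},G_{x,r}]\subset G_{x,2r}$, and $gG_{x,r}g^{-1}=G_{gx,r}$ whenever $gx\in\mathcal A$.
\end{enumerate}

Call a subspace of $\mathcal A$ \textit{rational} if it is parallel to one spanned by cocharacters. Fix a rational plane $\Pi$ through $o$ such that any two linearly independent elements of $\Phi\cup(\Phi-\Phi)$ remain independent on $\Pi$. Evaluating cocharacters at a uniformizer, we obtain a subgroup $\Lambda\cong\mathbb Z^2$ of $S\cap G'$ that acts on $\Pi$ as a lattice of translations. Roots take integer values on $\Lambda$. An element $\lambda\in\Lambda$ centralizes $Z_0$, and also the root group of $\beta$ if $\beta(\lambda)=0$. We write $\Lambda_\ell$ for the stabilizer of a rational line $\ell\subset\Pi$.

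Fix an irrational $r>0$ and a number $r'$ with $\max(r/2,r-1)<r'<r$, and put $H_x=G_{x,r}$. To each root length attach a number between $\max(r/2,r-1)$ and $r'$. We require that these numbers increase with the length and that, together with $1$ and $r$, they are linearly independent over $\mathbb Q$. Let $s_\psi$ be the number attached to the linear part of $\psi$. The lines $\{\psi=r\}$ and $\{\psi=s_\psi\}$ of $\Pi$ are the \textit{hard wall} and the \textit{soft wall} of $\psi$.

By linear independence, all these walls are distinct, and no hard wall passes through the intersection point of two soft walls. Nor does a third soft wall. Indeed, the three roots would have the same length and their restrictions to $\Pi$ would be collinear. This contradicts the choice of $\Pi$, because three points of a sphere are never collinear.

Define the \textit{band} of $\psi$ as $\{x\in\Pi:|\psi(x)-s_\psi|\leq2\delta\}$. By periodicity we can take $\delta>0$ so small that:
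\begin{itemize}
\item no band meets a parallel band or a parallel hard wall;
\item the intersection of two bands meets no third band and no hard wall;
\item some number $s$ satisfies $r/2<s<s_\psi-2\delta$ for all $\psi$.
\end{itemize}

\begin{rmk}\label{commute}
If $\psi(x)\geq s_\psi-2\delta$ then $U_\psi\subset G_{x,s}$. By (B4), every group $H$ with $G_{x,2s}\subset H\subset G_{x,s}$ is normal in $G_{x,s}$, and $G_{x,s}$ acts on $X^H$ through a finite \emph{abelian} group. This applies to $H=H_x$, and we will use it constantly.
\end{rmk}

\subsection{Fields and their energy}

\begin{dfn}{(Branched line)}
A \textit{branched line} for $\psi$ is a graph $\Theta_\psi$ with finitely many edges, together with a height function to $\mathbb R$. It is the union of finitely many paths, the \textit{strands}, each of which the height maps homeomorphically onto $\mathbb R$. The vertices have heights in $(s_\psi-2\delta,s_\psi+2\delta)$, and all strands share the two unbounded edges. Each strand has a positive probability, and each edge has a \textit{label} in $U_\psi$. One strand, the \textit{trunk}, has only trivial labels.
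\end{dfn}

Choose a branched line for one $\psi$ in each $\Lambda$-orbit and transport it to the others, conjugating the labels. A \textit{leaf} $\omega$ is a choice of one strand for each $\psi$. We make these choices independently at random, and write $\mathbb E$ for the expectation. The \textit{state} $\omega(x)$ at $x\in\Pi$ is the family of the points of height $\psi(x)$ on the chosen strands. At most two of its coordinates are random. Let $p(\sigma)$ be the probability of a state $\sigma$ at $x$.

A \textit{branch line} is a line of $\Pi$ on which some $\psi$ equals the height of a vertex of $\Theta_\psi$. Branch lines and hard walls are called \textit{singular}.

\begin{dfn}{(Field)}
A \textit{field} on a $\Lambda$-invariant subset of $\Pi$ is a $\Lambda$-equivariant choice of a point $u(x,\sigma)\in X^{H_x}$ for each $x$ in the subset and each state $\sigma$ at $x$.
\end{dfn}

The labels prescribe a twist on arrival at the top of an edge. Precisely, let $e$ be a segment or a convex polygon whose relative interior is not crossed by a singular line. For a leaf $\omega$ and $x\in e$, put
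$$u^e_\omega(x)=v\,u(x,\omega(x)).$$
Here $v$ is a product over those $\psi$ for which $\psi<\psi(x)$ on the relative interior of $e$ and the chosen strand has a vertex at height $\psi(x)$. Such a $\psi$ contributes the label of the edge of that strand just below that vertex. The order of the factors is irrelevant by Remark \ref{commute}.

\begin{dfn}{(Energy)}
A \textit{subdivision} of a rational line $\ell$ is a locally finite $\Lambda_\ell$-invariant subset that contains all points where a singular line crosses $\ell$. The \textit{energy} of a field defined on it is
$$E_\ell(u)=\sum_{e=[x,x']}\frac{\mathbb E\,d(u^e_\omega(x),u^e_\omega(x'))^2}{|x-x'|},$$
where $e$ runs over the segments of the subdivision modulo $\Lambda_\ell$. We write $I_\ell$ for the infimum of $E_\ell$.
\end{dfn}

On the interior of a segment $e=[x,x']$ the groups $H_\bullet$ have a constant value $H_e\subset H_x\cap H_{x'}$. So a field extends to a finer subdivision by geodesic interpolation, with the same energy. Restricting to a coarser subdivision does not increase the energy. Hence $I_\ell$ does not depend on the subdivision.

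These infima need not be attained, so we pass to limits. A \textit{limit} of $X$ is an ultralimit $X'$ of copies of $X$ with varying base points. It is a complete CAT(0) space, and an ultralimit of limits is a limit. The elements of $G$ that move the base points by a bounded amount act on $X'$, and their translation lengths do not decrease. \emph{By $X'^H$ we always mean the ultralimit of the sets $X^H$.} With this convention every field with values in a limit still has $E_\ell\geq I_\ell$.

\begin{rmk}\label{descend}
Let $H\subset H'$ be compact open groups acting on $X'$. A point of $X'^H$ that is fixed by $H'$ belongs to $X'^{H'}$, because $H'/H$ is finite and so the $H'$-orbits of the approximating points have diameter tending to zero.
\end{rmk}

\begin{rmk}\label{limits}
Suppose that a family of fields has bounded energy, along an ultrafilter, on every subdivision of every rational line. Then it has a limit. To see this, take as base point the value on the trunks at some $x_0$. Any point of $\Pi$ is joined to $x_0$ by two rational segments, so all values on the trunks stay at bounded distance. Hence $\Lambda$ acts on the limit, and so does $H_{x_0}$. These two groups generate a group that contains every root group and every $H_x$. In particular the labels act, so the other values stay at bounded distance too.
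\end{rmk}

A field on all of $\Pi$, with values in a limit of $X$, is \textit{minimal} if $E_\ell(u)=I_\ell$ for every subdivision of every rational line.

\begin{thm}\label{minimal}
For any choice of branched lines, there is a minimal field.
\end{thm}

By Remark \ref{limits}, it suffices to prove the following and let $\mathcal L$ grow and $\varepsilon$ shrink.

\begin{prp}\label{bochner}
Let $\mathcal L$ be a union of finitely many $\Lambda$-orbits of rational lines that contains all singular lines, and let $\varepsilon>0$. There is a field $u$ on the vertices of the arrangement $\mathcal L$ with $E_\ell(u)\leq I_\ell+\varepsilon$ for all $\ell\in\mathcal L$.
\end{prp}

Adding lines only strengthens the statement, so we assume that no edge of the arrangement joins two points of the same $\Lambda$-orbit.

\subsection{The case of double crossings}

We first assume that no three lines of $\mathcal L$ meet. For later use we allow the hard wall of $\psi$ to be $\{\psi=r_\psi\}$, where $r_\psi\in(s,2s)$ is constant on $\Lambda$-orbits. Then $H_x$ is the group generated by $Z_r$ and the $U_\psi$ with $\psi(x)\geq r_\psi$. For an edge $e$ at a vertex $x$ we have $G_{x,2s}\subset H_e\subset H_x\subset G_{x,s}$, so Remark \ref{commute} applies to both groups.

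Let $u$ be a field, $x=\ell\cap\ell'$ a vertex, $\sigma$ a state at $x$, and $y=u(x,\sigma)$. Condition on $\omega(x)=\sigma$. For an edge $e=[x,x']$ write $u^e_\omega(x)=vy$ as above, and define a random vector in the tangent cone at $y$ by
$$\xi_e=\frac{\log_y\left(v^{-1}u^e_\omega(x')\right)}{|x-x'|}.$$
It is fixed by $H_e$. Put
$$S(x,\sigma)=\sum_{e\subset\ell,\ e'\subset\ell'}\mathbb E\big[\langle\xi_e,\xi_{e'}\rangle\mid\omega(x)=\sigma\big],$$
a sum of four terms. If $\theta_x$ is the angle between $\ell$ and $\ell'$, we claim that
\begin{equation}\label{eq1}
\sum_{x\bmod\Lambda}\ \sum_\sigma\frac{p(\sigma)}{\sin\theta_x}\,S(x,\sigma)\geq0.
\end{equation}
For each cell $R$ of the arrangement, apply Lemma \ref{polygon} to the values of $u^R_\omega$ at its corners. Take expectations and sum over the cells modulo $\Lambda$. On a side $e$ of $R$, the maps $u^R_\omega$ and $u^e_\omega$ differ by at most one label, the same at both ends. Since labels commute, a single group element carries $\xi_e,\xi_{e'}$ to the two vectors that Lemma \ref{polygon} attaches to the corner between $e$ and $e'$. Each edge at $x$ lies between two supplementary angles, so the terms $|\xi_e|^2$ cancel. What remains is twice the sum in \eqref{eq1}.

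Next we bound $S(x,\sigma)$ from above. Let $h$ be uniformly distributed in $H_x$. Let $\mu$ be the sum, over the two edges $e\subset\ell$ at $x$, of the conditional laws of $h\xi_e$. Define $\mu'$ likewise for $\ell'$. Then
\begin{equation}\label{eq2}
S(x,\sigma)=\iint\langle\xi,\xi'\rangle\,d\mu(\xi)\,d\mu'(\xi').
\end{equation}
There are two reasons for this. First, given $\sigma$, the vector $\xi_e$ depends only on the strand of the branched line (if any) that has $\ell'$ as a branch line, and symmetrically for $\xi_{e'}$. So the two vectors are independent. Second, a hard wall through $x$ is $\ell$ or $\ell'$, so each generator of $H_x$ lies in $H_e$ or $H_{e'}$. These subgroups are normal, hence $H_x=H_{e'}H_e$, and $\langle h\xi_e,\xi_{e'}\rangle=\langle\xi_e,\xi_{e'}\rangle$ for all $h\in H_x$.

Fields form a complete CAT(0) space for the metric
$$\mathbf d(u,w)^2=\sum_{x\bmod\Lambda}\ \sum_\sigma p(\sigma)\,d(u(x,\sigma),w(x,\sigma))^2.$$
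Fix a field $u_0$. For $t>0$ let $u=u_t$ minimize $\sum_{\ell\bmod\Lambda}E_\ell+t\,\mathbf d(\cdot,u_0)^2$. Comparison with a field that almost minimizes $\sum E_\ell$ shows that $t\,\mathbf d(u_t,u_0)^2\to0$ as $t\to0$.

The point $y=u(x,\sigma)$ minimizes on $X^{H_x}$ the sum of the terms in which it occurs. Average this function over $H_x$. The result is an $H_x$-invariant uniformly convex function on $X$, unchanged on $X^{H_x}$, so $y$ minimizes it on all of $X$. By the first variation formula,
$$\int\langle\xi,\zeta\rangle\,d(\mu+\mu')(\xi)\leq\tau|\zeta|,\qquad\text{where }\tau=t\,d(y,u_0(x,\sigma)),$$
for every tangent vector $\zeta$. Let $m$ be the resultant of $\mu$, as in (A2). Taking $\zeta=m$ and using \eqref{eq2}, we get
$$S(x,\sigma)\leq\int\langle m,\xi'\rangle\,d\mu'(\xi')\leq\tau|m|-|m|^2\leq\tfrac12(\tau^2-|m|^2).$$
The same bound holds with the resultant $m'$ of $\mu'$. By \eqref{eq1}, all the resultants therefore have norm at most $Ct\,\mathbf d(u,u_0)$, with $C$ independent of $t$.

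Finally, let $w$ be any field. By (A1) and (A2), the derivative of the convex function $E_\ell$ at $u$ in the direction of $w$ is at least $-2\sum p(\sigma)|m|\,d(u(x,\sigma),w(x,\sigma))$, summed over the vertices of $\ell$ modulo $\Lambda_\ell$ and their states. Hence
$$E_\ell(u_t)\leq E_\ell(w)+C't\,\mathbf d(u_t,u_0)\,\mathbf d(u_t,w).$$
The last term tends to zero, so $E_\ell(u_t)\to I_\ell$ for every $\ell\in\mathcal L$.

\subsection{The general case}

No three branch lines meet. Keep them fixed, and translate every other orbit of lines of $\mathcal L$ by a generic amount of size at most $\eta$, changing the numbers $r_\psi$ accordingly. The new arrangement has only double crossings. We mark the new objects with a tilde. For small $\eta$, each old vertex $x$ becomes a connected cluster of vertices $\tilde x$ joined by \textit{short} edges, of length $O(\eta)$. The other edges correspond to the old edges. The groups $\tilde H_{\tilde x}$ of the cluster are normal subgroups of $H_x$ and generate it.

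For a leaf $\omega$, let $v(\tilde x,\omega)$ be the product, over the $\psi$ with $\psi(\tilde x)<\psi(x)$, of the labels of the edges of $\omega$ that end at height $\psi(x)$. Given a field $w$ on $\ell$, the formula
$$\tilde w(\tilde x,\omega(\tilde x))=v(\tilde x,\omega)\,w(x,\omega(x))$$
defines a field on $\tilde\ell$. It has no energy on short edges, and the same distances as $w$ on the others. So $\limsup_{\eta\to0}I_{\tilde\ell}\leq I_\ell$.

By the previous case there is a field $\tilde u$ with $E_{\tilde\ell}(\tilde u)\leq I_{\tilde\ell}+\eta$ for all $\tilde\ell$. These energies are bounded. So for each leaf the points $v(\tilde x,\omega)^{-1}\tilde u(\tilde x,\omega(\tilde x))$, with $\tilde x$ in the cluster of $x$, are within $O(\sqrt\eta)$ of each other. Each is fixed by the corresponding $\tilde H_{\tilde x}$, and $H_x$ is the product of these groups. Hence they are all within $O(\sqrt\eta)$ of $X^{H_x}$.

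In each cluster choose, equivariantly, a vertex $\tilde x$ that lies on all branch lines through $x$. The states at $x$ and $\tilde x$ then correspond. Let $u(x,\sigma)$ be the projection of $\tilde u(\tilde x,\sigma)$ to $X^{H_x}$. We obtain $E_\ell(u)\leq E_{\tilde\ell}(\tilde u)+O(\sqrt\eta)$. This proves Proposition \ref{bochner} and Theorem \ref{minimal}.

\section{Obtaining products at the crossings}

We now exploit the freedom in the choice of the branched lines. They do not appear in the final statement, Theorem \ref{potential}, which is all that we need later.

For a compact group $V$ with normalized Haar measure, put $D_V(y)=\int_Vd(y,vy)^2\,dv$, and write $D_\psi=D_{U_\psi}$. Fix $\kappa>0$. Subdivide a rational line $\ell$ periodically, including all its crossings with hard and soft walls. For a $\Lambda_\ell$-equivariant map $w$ on the subdivision with $w(x)\in X^{H_x}$, put
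$$F_\ell(w)=\sum_{[x,x']}\frac{d(w(x),w(x'))^2}{|x-x'|}+\kappa\sum_\psi|\psi|_\ell\,D_\psi(w(x_\psi)).$$
Both sums are modulo $\Lambda_\ell$. The second runs over the $\psi$ whose slope $|\psi|_\ell$ along $\ell$ is not zero, and $x_\psi$ is the point of $\ell$ on the soft wall of $\psi$. Let $J_\ell$ be the infimum of $F_\ell$. As before, it does not depend on the subdivision, and it is also a lower bound for maps into limits.

\begin{thm}\label{potential}
There are a limit $X'$ and a $\Lambda$-equivariant map $u:\Pi\to X'$ with $u(x)\in X'^{H_x}$ such that:
\begin{enumerate}[label=(\roman*)]
\item $F_\ell(u)=J_\ell$ for every subdivision of every rational line.
\item Suppose that the soft walls of $\psi,\psi'$ cross at $x$, and put $y=u(x)$. Let $x^\pm$ be the points where $\psi-s_\psi=\psi'-s_{\psi'}=\pm\delta$. Let $C$ be the closed convex hull of $u(x^+)$, $u(x^-)$ and $U_\psi U_{\psi'}y$. Then for all $z\in C$, $v\in U_\psi$ and $v'\in U_{\psi'}$,
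\begin{equation}\label{eq3}
d(z,vv'y)^2+d(z,y)^2=d(z,vy)^2+d(z,v'y)^2.
\end{equation}
\end{enumerate}
\end{thm}

\subsection{Adding edges of small probability}

\begin{lem}\label{cell}
Let $u$ be a minimal field and let $\psi,\psi'$ have non-parallel bands. Choose a bounded edge in each of $\Theta_\psi,\Theta_{\psi'}$, and let $R\subset\Pi$ be the parallelogram lying under the two edges. Consider the map on $R$ given by the values of $u$ on these edges, multiplied by the corresponding labels on the two upper sides. This map is affine in the sense of Definition \ref{flat}.
\end{lem}

\begin{proof}
Take a rational segment whose interior lies in the interior of $R$, and subdivide the line $\ell$ that contains it. The values of our map at interior points of the segment occur in $E_\ell$ only through the energy of the path along this segment, which has a constant weight. By minimality this path is a geodesic of constant speed. Lemma \ref{affine} now applies.
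\end{proof}

A \textit{marking} is a $\Lambda$-equivariant choice, for each $\psi$, of a finite family $S_\psi$ of at least two pairs $(v,\sigma)$. Here $v\in U_\psi$, and $\sigma\in\Theta_\psi$ has height in $(s_\psi-2\delta,s_\psi+2\delta)$. For non-parallel bands, a field $u$ defines
$$\phi:S_\psi\times S_{\psi'}\to X',\qquad\phi\big((v,\sigma),(v',\sigma')\big)=vv'\,u\big(x,(\sigma,\sigma')\big),$$
where $x$ is the point determined by the two heights. We use the notion of flat map from Definition \ref{flat}.

\begin{prp}\label{marking}
For any branched lines and any marking, there is a minimal field for which all the maps $\phi$ are flat.
\end{prp}

\begin{proof}
Minimality and $N$-flatness pass to limits. So it suffices to obtain $N$-flatness for each $N$, which we do by induction, for all branched lines and markings at once. The case $N=0$ is Theorem \ref{minimal}.

Assume the case $N$. We may suppose that the points of each $S_\psi$ have distinct heights. Indeed, we can raise the $i$-th point by $i\eta$ along a strand and then let $\eta\to0$. The points $x$ move along fixed rational lines, so the values of $\phi$ change by $O(\sqrt\eta)$, uniformly over minimal fields.

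Turn the marked points into vertices, leaving the label of a subdivided edge on its top piece. For any two marked pairs $(v,\sigma)$ and $(v_1,\sigma_1)$ with $\sigma$ lower than $\sigma_1$, add an edge from $\sigma$ to $\sigma_1$ with label $v^{-1}v_1$, and complete it to a new strand. Give the new strands total probability $\eta$, and multiply the old probabilities by $1-\eta$. Add to the marking the midpoint of each new edge, paired with $v$.

By induction there is a minimal field $u_\eta$ for the new branched lines that is $N$-flat on the enlarged marking. By Lemma \ref{cell}, the quadruples of values of $\phi$ on the old marking are parallelograms, whose centers and midpoints of sides are the values on the enlarged marking. So $u_\eta$ is $(N+1)$-flat on the old marking.

Let $I_\ell^\eta$ be the infimum of the energy for the new branched lines. Extending an old field arbitrarily to the new states shows that $\limsup_{\eta\to0}I^\eta_\ell\leq I_\ell$. The restriction of $u_\eta$ to the old states has energy at most $(1-\eta)^{-2}I^\eta_\ell$. Therefore a limit of these restrictions is minimal and $(N+1)$-flat.
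\end{proof}

\subsection{From labels to potentials}

\begin{proof}[Proof of Theorem \ref{potential}]
Let $v_1,\ldots,v_n$ represent the cosets $U_\psi/U_{\psi+r}$, and note that $U_{\psi+r}\subset H_x$ on the band of $\psi$. For small $\eta>0$, let $\Theta_\psi$ consist of the trunk and $n$ further edges from height $s_\psi$ to height $s_\psi+\eta$. The $i$-th has label $v_i$ and probability $\kappa\eta/n$. Mark the points of the trunk at heights $s_\psi\pm\delta$, paired with $1$, and the point at height $s_\psi$, paired with each $v_i$. Let $I_\ell^\eta$ be the corresponding infimum.

We check that $\limsup_{\eta\to0}I^\eta_\ell\leq J_\ell$. Let $w$ be a competitor for $F_\ell$. For $\sigma\in\Theta_\psi$ at relative height $t$ on the $i$-th new edge, let $R_\sigma(z)$ be the point of parameter $t$ on the geodesic $[z,v_iz]$. For $\sigma$ on the trunk let $R_\sigma$ be the identity. Around a point $x$ where one or two soft walls cross $\ell$, take a segment of length $O(\eta)$ that contains the nearby branching. On it, define a field by $R_\sigma w(x)$ or $R_{\sigma'}R_\sigma w(x)$, according to the number of walls. Elsewhere keep the values of $w$.

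On such a segment, states on the trunks contribute no energy. States that leave the trunk only in the coordinate $\psi$ contribute at most $\kappa|\psi|_\ell D_\psi(w(x))$. States that leave it in two coordinates have probability $O(\eta^2)$ and contribute $O(\eta)$. This gives the bound.

Now take the minimal field of Proposition \ref{marking}, and let $u_\eta(x)$ be its value on the trunks. Given a subdivision for $F_\ell$, refine it by the crossings with branch lines. In $E_\ell$ keep only the states that leave the trunk in at most one coordinate. By the Cauchy-Schwarz inequality,
$$\frac{I^\eta_\ell}{(1-\kappa\eta)^2}\geq\sum_{[x,x']}\frac{d(u_\eta(x),u_\eta(x'))^2}{|x-x'|}+\kappa\sum_\psi|\psi|_\ell\int_{U_\psi}d\big(u_\eta(x_\psi),v\,u_\eta(x'_\psi)\big)^2dv,$$
where $x'_\psi\in\ell$ has height $s_\psi+\eta$. The energy bound on the trunks also gives $d(u_\eta(x_\psi),u_\eta(x'_\psi))=O(\sqrt\eta)$. As in Remark \ref{limits}, the maps $u_\eta$ have a limit $u$, and it satisfies (i).

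The maps $\phi$ remain flat in the limit. By Lemma \ref{product}, the difference of the two sides of \eqref{eq3} is constant on $C$. Its average over $z\in U_\psi y$ is zero, because this orbit is invariant under $v$. This proves (ii).
\end{proof}

\section{Lowering the depth}

Fix a primitive element $a\in\Lambda$ on which no root vanishes, and scale $\Sigma$ so that the vector $a$ has length one. Let $c=\inf_{y\in X}d(y,ay)$. For $r>0$ let $I(r)$ be the infimum of $\int_0^1|\dot\gamma|^2$ over all piecewise geodesic paths $\gamma:\mathbb R\to X$ with
$$\gamma(t+1)=a\gamma(t),\qquad\gamma(t)\in X^{G_{ta,r}}.$$
Define $I(0)$ in the same way with the groups $P_{ta}$. This section is devoted to:

\begin{thm}\label{depth}
We have $I(0)=c^2$.
\end{thm}

\subsection{Free roots}

Let $u$ be the map of Theorem \ref{potential}. We first record two properties of $F_\ell$. They remain true if the $D_\psi$ are replaced by functions $D_V$, where $V$ is a compact group that acts on $X'$ and normalizes the relevant $H_x$.

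\begin{lem}\label{minimizers}
A map minimizes $F_\ell$ if and only if the derivative is non-negative whenever a single point (with its translates) moves along a geodesic in $X'^{H_x}$. If $w,w'$ are two minimizers, then $d(w(x),w'(x))$ does not depend on $x$, and each distance that occurs in $F_\ell$ is the same for $w$ and $w'$.
\end{lem}

\begin{proof}
The functional is a finite positive combination of squared distances. It is convex, and by (A1) its derivative towards a competitor is the sum of the derivatives at the single points. For the second statement, the midpoint of $w$ and $w'$ has no smaller value, so (A3) applies to every term.
\end{proof}

Call $\psi\in\Psi$ \textit{free} if $U_\psi$ fixes $u(x)$ whenever $\psi(x)\geq s_\psi$. Call a root free if every $\psi$ with that linear part is free.

\begin{lem}\label{propagate}
If $U_\psi$ fixes $u(x)$ for one point $x$ of the soft wall of $\psi$, then $\psi$ is free.
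\end{lem}

\begin{proof}
Let $v\in U_\psi$ and let $\ell$ be the soft wall. The element $v$ commutes with $\Lambda_\ell$. By Remark \ref{commute} it preserves the sets $X'^{H_x}$ and the potentials along $\ell$. So $vu$ is another minimizer of $F_\ell$. It agrees with $u$ at one point, hence on all of $\ell$ by Lemma \ref{minimizers}.

Now let $\ell$ be a rational line transverse to the wall. The element $v$ fixes the values of $u$ at both ends of the segment $\ell\cap\{s_\psi\leq\psi\leq r\}$. As $r-s_\psi<1$, this segment is disjoint from its $\Lambda_\ell$-translates. Replacing $u$ by $vu$ on it, and equivariantly on its translates, gives another minimizer. Again it must equal $u$. Finally, $v\in H_x$ when $\psi(x)\geq r$.
\end{proof}

\subsection{All roots are free}

The next lemma is where we use that $\Phi$ is irreducible of rank at least two.

\begin{lem}\label{mirror}
Let $\alpha$ be a root with $2\alpha\notin\Phi$, and let $\Phi_1$ be a $W$-invariant set of free roots. Assume that for each root $\beta\notin\Phi_1$ not proportional to $\alpha$, all roots in $\beta+\mathbb Z\alpha$ other than $\beta$ and $\rho_\alpha\beta$ belong to $\Phi_1$ and are shorter than $\beta$. Then every root that is neither proportional nor orthogonal to $\alpha$ is free.
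\end{lem}

\begin{proof}
Let $\ell=\Pi\cap\ker\alpha$. The group $L_\alpha$ fixes $\ell$ pointwise, so it normalizes $H_x$ for $x\in\ell$, and it commutes with $\Lambda_\ell$. We will modify $F_\ell$ into an $L_\alpha$-invariant functional $F'$ that $u$ still minimizes.

First delete the terms $D_\psi$ with linear part in $\Phi_1$. They vanish at $u$, and so do their derivatives.

Take a remaining $\psi$, and put $x=x_\psi$, $y=u(x)$ and $\psi^*=\psi\circ\rho_\alpha$. Let $V$ be generated by $H_x$ and the groups $U_{\psi+i\alpha}$ with $i\in\mathbb Z$ and $\psi+i\alpha\in\Psi$. All these functions take the value $s_\psi$ at $x$, so $V/H_x$ is abelian. By (B1), $L_\alpha$ normalizes $V$, since $U_{j\psi+i\alpha}\subset H_x$ for $j\geq2$.

If $\psi^*=\psi$, the hypothesis gives $V=U_\psi H_x$, so $D_\psi=D_V$ on $X'^{H_x}$. If $\psi^*\neq\psi$, the soft walls of $\psi$ and $\psi^*$ cross at $x$, and $|\psi|_\ell=|\psi^*|_\ell$. In this case replace $D_\psi+D_{\psi^*}$ by $D_V$. The resulting functional $F'$ is $L_\alpha$-invariant.

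To see that $u$ minimizes $F'$, we check the condition of Lemma \ref{minimizers} at a point $x$ where a replacement was made. We may take its neighbors in the subdivision to be the points $x^\pm$ of Theorem \ref{potential}, which lie on $\ell$. The functions $\psi+i\alpha$ other than $\psi,\psi^*$ are free and have shorter linear parts, so their groups fix $y$. Let $v\in U_\psi$ and $v^*\in U_{\psi^*}$ be independent and uniformly distributed. Then $vv^*y$ is uniformly distributed on $Vy$. Writing $[\,\cdot\,]$ for the law of a point, put
$$\nu=[u(x^+)]+[u(x^-)]+2\kappa\delta\big([vy]+[v^*y]\big),$$
$$\nu'=[u(x^+)]+[u(x^-)]+2\kappa\delta\big([vv^*y]+[y]\big).$$
By (A1), the condition for $F_\ell$ at $x$ says that $y$ is the barycenter of $\nu$, and the condition for $F'$ says that $y$ is the barycenter of $\nu'$. Both barycenters lie in $C$. By \eqref{eq3}, the functions $\int d(z,\cdot)^2d\nu$ and $\int d(z,\cdot)^2d\nu'$ agree for $z\in C$. So the barycenters coincide, and $u$ minimizes $F'$.

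For $b\in L_\alpha$ the map $bu$ also minimizes $F'$. By Lemma \ref{minimizers}, the function $q(v)=d(y,vy)^2$ on $V$ is therefore invariant under conjugation by $L_\alpha$.

Still assuming $\psi^*\neq\psi$, let $M$ be the quotient of $V$ by the stabilizer $\{q=0\}$ of $y$, written additively. The group $L_\alpha$ acts on $M$, and $q$ descends to an invariant function that vanishes only at $0$. We have $M=M_1+M_2$, where $M_1,M_2$ are the images of $U_\psi,U_{\psi^*}$. Taking $z=y$ in \eqref{eq3} gives
$$q(v_1+v_2)=q(v_1)+q(v_2)\qquad(v_1\in M_1,\ v_2\in M_2).$$
In particular $M_1\cap M_2=0$, since an element $v$ of the intersection has $0=q(v-v)=2q(v)$.

Say that $\psi^*-\psi$ is a positive multiple of $\alpha$, and let $b\in U_\alpha$. By (B1), $b$ fixes $M_2$ pointwise and sends $v_1\in M_1$ to $v_1+v_2$ for some $v_2\in M_2$. Then $q(v_1)=q(v_1)+q(v_2)$, so $v_2=0$. Hence $U_\alpha$ acts trivially on $M$, and by symmetry so does $U_{-\alpha}$. But by (B2) some element of $L_\alpha$ exchanges $M_1$ and $M_2$. So $M=0$, and $\psi$ is free by Lemma \ref{propagate}.
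\end{proof}

\begin{prp}\label{free}
Every root is free.
\end{prp}

\begin{proof}
Let $\alpha$ have maximal length. Every root $\beta$ not proportional to $\alpha$ has $|\langle\beta,\alpha^\vee\rangle|\leq1$, so the only roots in $\beta+\mathbb Z\alpha$ are $\beta$ and $\rho_\alpha\beta$. Lemma \ref{mirror} applies with $\Phi_1=\emptyset$. This settles all roots except those that are proportional or orthogonal to every root of maximal length.

Such roots exist only in types $C_n$ and $BC_n$, $n\geq2$. In the usual coordinates they are the $\pm2e_i$, and in type $BC_n$ also the $\pm e_i$. The roots in $\Phi_1=\{\pm e_i\pm e_j:i\neq j\}$ are already free. Lemma \ref{mirror} applies to this $\Phi_1$ and $\alpha=e_i-e_j$, and settles the remaining roots.
\end{proof}

\subsection{From large depth to depth zero}

\begin{proof}[Proof of Theorem \ref{depth}]
Let $\ell=\mathbb Ra$, and include in its subdivision the points where some $\psi$ equals $r'$. By Proposition \ref{free}, $u(x)$ is fixed by every $U_\psi$ with $\psi(x)\geq r'$. By Remark \ref{descend}, the values of $u$ on the subdivision are limits of points of $X$ with the same property. Replace each of these points by the barycenter of its $Z_0$-orbit. This operation is $1$-Lipschitz, commutes with $a$ and preserves each $X^{U_\psi}$, and it produces points fixed by $G_{x,r'}$. Joining them by geodesics shows that $I(r')\leq J_\ell$. As $\kappa\to0$ we have $J_\ell\to I(r)$, so $I(r')\leq I(r)$.

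This holds for every irrational $r$ and every $r'$ with $\max(r/2,r-1)<r'<r$. Since $I$ is non-increasing, it is constant on $(0,\infty)$. Clearly $I(r)\geq c^2$ for all $r\geq0$. By continuity of the action, the points with open stabilizer are dense in $X$. For such a point $y$, the piecewise geodesic through the points $a^ky$ is admissible when $r$ is large. Hence $I(r)=c^2$ for all $r>0$.

Now let $r\to0$, and take admissible paths $\gamma$ with energy at most $c^2+r$. As above we may assume that $Z_0$ fixes them. Let $0=t_0<\cdots<t_k=1$ be the parameters at which some $\psi$ vanishes. If $\psi(t_ia)\geq0$, then $\psi(ta)\geq r$ for some $t$ with $|t-t_i|=O(r)$. So $U_\psi$ moves $\gamma(t_i)$ by $O(\sqrt r)$. The compact group $P_{t_ia}$ is generated by $Z_0$ and finitely many such $U_\psi$, and by Baire's theorem words of bounded length suffice. Hence $\gamma(t_i)$ is within $O(\sqrt r)$ of a point fixed by $P_{t_ia}$. Joining these points by geodesics gives $I(0)\leq c^2$.
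\end{proof}

\section{Obtaining the building inside $X$}

\subsection{A homothety in a limit}

The $W$-conjugates of $a$ generate an abelian group $\Lambda'\subset G'$. As $W$ is irreducible, $\Lambda'$ acts on $\mathcal A$ as a lattice of translations.

\begin{lem}\label{torus}
Let $G'$ act by isometries on a complete CAT(0) space $X'$, and suppose that $a$ has translation length at least $c$.
\begin{enumerate}[label=(\roman*)]
\item If every $W$-conjugate of $a$ moves $y\in X'$ by at most $c$, there is a $\Lambda'$-equivariant map $\mathcal A\to X'$ that sends $o$ to $y$ and multiplies distances by $c$.
\item Every equivariant $c$-Lipschitz map $f:\Sigma\to X'$ is a homothety of ratio $c$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), $y$ lies in the minimal set of each of these commuting generators. Splitting the minimal sets one after the other (\cite{bh}, II.6.8 and II.6.9), we find a flat through $y$, possibly a point, on which $\Lambda'$ acts by translations. So the translation length on $\Lambda'$ extends to a Euclidean seminorm on $\mathcal A$. It is $W$-invariant and equals $c$ on $a$, hence it is $c|\cdot|$.

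For (ii), apply (i) to $y=f(x)$ with $x\in\mathcal A$. We get $d(f(x),f(x+\lambda))=c|\lambda|$ for $\lambda\in\Lambda'$. By the triangle inequality the same holds for $t\lambda$ with $0\leq t\leq1$, and these vectors are dense in $\mathcal A$. Any two points of $\Sigma$ lie in a $G'$-translate of $\mathcal A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove it with $c$ the translation length of $a$. Take paths whose energies tend to $I(0)=c^2$, and pass to the limit $X'$ based at their initial points. The group $G'=\langle P_o,a\rangle$ acts on $X'$. The limit path $\gamma$ has energy at most $c^2$, while $a$ has translation length at least $c$. So $\gamma$ is a geodesic of speed $c$ on $[0,1]$. The point $y=\gamma(0)$ is fixed by $P_o$, which contains representatives of $W$. Lemma \ref{torus}(i) gives a map $f:\mathcal A\to X'$, and $f(ta)=\gamma(t)$.

Each $\psi=\beta+k$ vanishes at some point $x=ta$, and then $U_\psi$ fixes $f(x)$. By equivariance it fixes $f(x+\lambda)$ for all $\lambda\in\Lambda'$ with $\beta(\lambda)\geq0$, and by convexity it fixes $f(\{\psi\geq0\})$. Likewise $Z_0$ fixes $f(\mathcal A)$. So $P_x$ fixes $f(x)$ for every $x\in\mathcal A$.

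Let $n\in G'$ normalize $S$ and act on $\mathcal A$ as a reflection. It normalizes $\Lambda'$ and fixes $f(x)$ for $x$ on its wall. Hence $nf$ and $fn$ agree on $x+\Lambda'$, and so on $\mathcal A$. A closed chamber $\mathcal C\subset\mathcal A$ is a strict fundamental domain for $G'$. Thus the formula $f(gx)=gf(x)$, for $x\in\mathcal C$, extends $f$ to a $G'$-equivariant map $\Sigma\to X'$. It is a homothety of ratio $c$, because any two points lie in a translate of $\mathcal A$.

For $x\in\mathcal C$, the point $f(x)$ lies in the convex hull of finitely many points $\lambda y$, hence in $X'^H$ for some open $H\subset P_x$. By Remark \ref{descend} it is a limit of points $f_i(x)\in X^{P_x}$. These define $G'$-equivariant maps $f_i:\Sigma\to X$ that converge to $f$. Let $\bar f_i(x)$ be the barycenter of the points $gf_i(g^{-1}x)$, $g\in G/G'$. The maps $\bar f_i$ are $G$-equivariant and satisfy $\lim d(\bar f_i(x),\bar f_i(x'))\leq c\,d(x,x')$. By Lemma \ref{torus}(ii), applied to their limit, equality holds.
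\end{proof}

\subsection{Conclusion}\label{conclusion}

We now prove Theorem \ref{Main}. The group $G$ has Property (T), so its lattices are finitely generated \cite{kazhdanT}. They are also square-integrable: for a suitable fundamental domain $\mathcal F$, the word length of the associated cocycle is square-integrable on $\mathcal F$ (\cite{shalom}, Section 2; see also \cite{salle}, Section 5). We can therefore induce the action (\cite{monod}, Appendix B). Let $\tilde X$ be the space of measurable maps $\varphi:G\to X$ with separable range that satisfy $\varphi(\gamma g)=\gamma\varphi(g)$ and are square-integrable on $\mathcal F$. With the $L^2$ metric it is a complete CAT(0) space, on which $G$ acts continuously by right translations. If $\Gamma=G$ we put $\tilde X=X$. Let $c$ be the translation length of $a$ on $\tilde X$.

Stabilizers of points of $\Sigma$ are open. So every $G$-equivariant map $\tilde f:\Sigma\to\tilde X$ has the form $\tilde f(x)(g)=f(gx)$ for a $\Gamma$-equivariant map $f:\Sigma\to X$. Moreover $d(f(x),f(x'))$ is at most $d(\tilde f(x),\tilde f(x'))$ times a constant that depends only on $x$ and $x'$.

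Let $Q\ni1$ be a compact generating set of $G$ that contains one of $\Gamma$. The set $Qo$ is finite. Consider pairs $i=(B,\varepsilon)$, with $B\supset Qo$ finite and $0<\varepsilon\leq1$. Let $\mathcal C_i$ be the set of equivariant maps with $d(\tilde f(x),\tilde f(x'))\leq c\,d(x,x')+\varepsilon$ on $B$. It is convex, and non-empty by Theorem \ref{main}. Let $C_i\subset X$ be the closure of $\{f(o):\tilde f\in\mathcal C_i\}$. The $C_i$ form a filtering family of closed convex sets, on which the generators of $\Gamma$ have uniformly bounded displacement.

In case (a) these sets are uniformly bounded. In case (b) they have empty boundary, since $\Gamma$ would fix any point of $\partial C_i$. In finite telescopic dimension, a filtering family of closed convex sets has a common point or a common boundary point (\cite{caply}, Theorem 1.1), so the $C_i$ have a common point. In both cases we can choose $\tilde f_i\in\mathcal C_i$ with $f_i(o)$ bounded.

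Then $\tilde f_i(o)$ is bounded in $\tilde X$. Indeed, fix an index $j$ and consider the functions $g\mapsto d(f_i(go),f_j(go))$ in $L^2(\Gamma\backslash G)$. The elements of $Q$ move them by a bounded amount, so by Property (T) they are at bounded distance from constants. They are also uniformly bounded on the image of $P_o$, which has positive measure. So their norms are bounded.

The maps $\tilde f_i$ therefore converge to a map into an ultrapower of $\tilde X$. Composing with the nearest point projection to $\tilde X$ gives an equivariant $c$-Lipschitz map $\tilde f:\Sigma\to\tilde X$. It is a homothety by Lemma \ref{torus}(ii). If $\Gamma=G$ we are done.

If $\Gamma$ is a lattice, consider the corresponding map $f:\Sigma\to X$. Geodesics of $\tilde X$ are pointwise geodesics almost everywhere, and the maps $g\mapsto f(gx)$ are locally constant. So $f$ sends geodesics to geodesics of constant speed. By Lemma \ref{affine}, on each apartment it pulls the metric back to a Euclidean seminorm. Along any wall there are three half-apartments any two of which form an apartment, and the first two may be prescribed. Replacing one half at a time, three times over, carries an apartment to itself by the reflection in the wall. Each step preserves the seminorm, being the identity on a half. So the seminorm is $W$-invariant, hence a multiple of the norm. The factor is the same for all apartments, because any two chambers lie in a common one. Thus $f$ is a homothety, and Theorem \ref{Main} is proved.

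\appendix
\section{Appendix}

Let $X$ be a complete CAT(0) space. The completed tangent cone at $y$ is a CAT(0) cone, with $\langle\xi,\xi'\rangle=|\xi||\xi'|\cos\angle(\xi,\xi')$. We write $\log_yz$ for the vector of length $d(y,z)$ pointing to $z$. We refer to \cite{bh} for these notions and to \cite{sturm} for barycenters. By Reshetnyak's theorem \cite{reshetnyak}, every closed polygon in $X$ is the image of the boundary of a convex Euclidean polygon, possibly degenerate and with the same side lengths, under a $1$-Lipschitz map of the filled polygon. We use three standard facts.

\begin{enumerate}[label=(A\arabic*)]
\item If $y_t,y'_t$, $0\leq t\leq1$, are the geodesics from $y$ to $z$ and from $y'$ to $z'$, then $d(y_t,y'_t)^2$ is convex, with derivative $-2\langle\log_yy',\log_yz\rangle-2\langle\log_{y'}y,\log_{y'}z'\rangle$ at $0$.
\item Let $\mu$ be a finitely supported positive measure on a tangent cone. Its \textit{resultant} $m$ is its barycenter multiplied by its mass. Then $\int\langle\xi,\zeta\rangle\,d\mu(\xi)\leq\langle m,\zeta\rangle$ for all $\zeta$, with equality for $\zeta=m$. The inequality is Jensen's, as $\langle\cdot,\zeta\rangle$ is concave. The equality comes from moving the barycenter along its ray.
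\item In (A1), if $2d(y_{1/2},y'_{1/2})^2=d(y,y')^2+d(z,z')^2$, then $d(y,y')=d(z,z')$ and $d(y,z)=d(y',z')$. Indeed, the Euclidean quadrilateral given by Reshetnyak's theorem must be a parallelogram.
\end{enumerate}

\begin{lem}\label{polygon}
Let $x_1,\ldots,x_k$ be the consecutive corners of a convex Euclidean polygon, with angles $\theta_i\in(0,\pi)$. Let $y_1,\ldots,y_k\in X$, and put $\xi_i^\pm=(\log_{y_i}y_{i\pm1})/|x_{i\pm1}-x_i|$. Then
$$\sum_i\frac{2\langle\xi_i^+,\xi_i^-\rangle-\cos\theta_i\,\big(|\xi_i^+|^2+|\xi_i^-|^2\big)}{\sin\theta_i}\geq0.$$
\end{lem}

\begin{proof}
Reshetnyak's theorem replaces the $y_i$ by a planar polygon with the same sides and no smaller angles. So we may assume $X=\mathbb R^2$, and then $X=\mathbb R$. Put $l_i=|x_{i+1}-x_i|$ and $t_i=(y_{i+1}-y_i)/l_i$, so that $\xi_i^+=t_i$ and $\xi_i^-=-t_{i-1}$. Move the $i$-th side of the polygon $(x_i)$ outwards by $\varepsilon t_i$. For small $|\varepsilon|$ the area becomes
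$$A(\varepsilon)=A(0)+\varepsilon\sum_il_it_i+\frac{\varepsilon^2}2\sum_i\frac{2t_it_{i-1}+\cos\theta_i\,(t_i^2+t_{i-1}^2)}{\sin\theta_i}.$$
The linear term vanishes, and $\sqrt A$ is concave by the Brunn-Minkowski inequality. So the last sum is non-positive, which is the claim.
\end{proof}

\begin{lem}\label{slope}
If $f(\lambda)+\mu g(\lambda)$ is a continuous convex function of $(\lambda,\mu)$ on a rectangle, then $g$ is constant.
\end{lem}

\begin{proof}
After smoothing in $\lambda$ by convolution, the Hessian has determinant $-g'(\lambda)^2$, which must be non-negative.
\end{proof}

\begin{dfn}\label{flat}
A map from a Euclidean parallelogram to $X$ is \textit{affine} if it is an affine map to $\mathbb R^2$ followed by an isometric embedding of the image. The images of the corners then form a \textit{parallelogram} in $X$.

Let $S,T$ be finite sets. Every map $\phi:S\times T\to X$ is \textit{$0$-flat}. It is \textit{$(N+1)$-flat} if the points $\phi(s,t),\phi(s',t),\phi(s',t'),\phi(s,t')$ always form a parallelogram, and the map $S^2\times T^2\to X$ given by the centers of these parallelograms is $N$-flat. It is \textit{flat} if it is $N$-flat for all $N$.
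\end{dfn}

\begin{lem}\label{affine}
Let $u$ be a map from a Euclidean parallelogram $R$ to $X$. Fix a dense set of directions that includes those of the sides. Assume that every segment in one of these directions, whose interior lies in the interior of $R$, is sent to a geodesic of constant speed. Then $u$ is affine.
\end{lem}

\begin{proof}
On the interior, the functions $d(u(\cdot),y)$ are convex in the directions of the sides, hence locally bounded. So the speeds in these directions are locally bounded and $u$ is locally Lipschitz. By continuity all segments in the interior are sent to geodesics, and $d(u(x),u(x'))$ is jointly convex. For small $\mu\geq0$ we can write
$$d\big(u(x+\lambda w),u(x+\lambda w+\mu v)\big)=\mu\,\|v\|_{x+\lambda w}.$$
By Lemma \ref{slope}, the speed $\|v\|$ does not depend on the point. Thus $d(u(x),u(x'))=\|x-x'\|$ for a seminorm, and the CAT(0) inequality forces the parallelogram law. The formula extends to the boundary, since every boundary point is an end of an admissible segment.
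\end{proof}

\begin{lem}\label{product}
Let $\phi:S\times T\to X$ be flat. For all $s,s'\in S$ and $t,t'\in T$, the function
$$z\mapsto d(z,\phi(s,t))^2+d(z,\phi(s',t'))^2-d(z,\phi(s',t))^2-d(z,\phi(s,t'))^2$$
is constant on the closed convex hull of the image of $\phi$.
\end{lem}

\begin{proof}
Embed $S$ in $S^2$ diagonally, iterate, and pass to the union. Do the same for $T$. We obtain an extension of $\phi$ for which all quadruples are parallelograms. Moreover, any $s,s'$ now have a midpoint: an element $s''$ such that $\phi(s'',t)$ is the midpoint of $\phi(s,t)$ and $\phi(s',t)$ for all $t$. The same holds in $T$. The image is closed under midpoints, so it is dense in the closed convex hull.

Opposite sides of a parallelogram have the same length. So we can write
$$d(\phi(s,t),\phi(s',t'))^2=d_S(s,s')^2+d_T(t,t')^2+2B(s,s';t,t'),$$
where $B$ is the inner product of the two sides. We claim that
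$$B(s_*,s';t,t')=B(s_*,s;t,t')+B(s,s';t,t')$$
for every $s_*$. For dyadic $\lambda,\mu\in[0,1]$, let $s_\lambda$ and $t_\mu$ interpolate from $s$ to $s'$ and from $t$ to $t'$. Then $z=\phi(s_\lambda,t_\mu)$ parametrizes the parallelogram affinely. By the CAT(0) inequality, $d(z,\phi(s_*,t))^2-d(z,\phi(s,t))^2$ extends to a continuous convex function of $(\lambda,\mu)$. It equals
$$d_S(s_*,s_\lambda)^2-\lambda^2d_S(s,s')^2+2\mu\big(B(s_*,s_\lambda;t,t')-\lambda B(s,s';t,t')\big).$$
By Lemma \ref{slope} the coefficient of $\mu$ is constant. Comparing $\lambda=0$ and $\lambda=1$ proves the claim.

By symmetry $B$ is additive in the second pair of variables too. So at every point $z=\phi(s_*,t_*)$ the function in the statement equals $2B(s,s';t,t')$.
\end{proof}

\end{document}
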